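\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\LOCAL}{$\mathsf{LOCAL}$\xspace}
\newcommand{\CONGEST}{$\mathsf{CONGEST}$\xspace}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\kl}{\operatorname{kl}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Local Rounding Is Optimal: Lower Bounds for Deterministic Distributed Approximation of Maximum Independent Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
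One round of randomized communication suffices to find an independent set of expected size $\Omega(n/\Delta)$ in an $n$-node graph of maximum degree $\Delta$. Deterministic algorithms reach this size by local rounding, in $O(\log^2\Delta+\log^* n)$ rounds, while the best published lower bound is $\Omega(\log^* n)$. We show that the quadratic dependence on $\log\Delta$ is essentially unavoidable.

For independent sets, we prove that a deterministic \LOCAL algorithm needs $\Omega(\log^2\Delta/\log\log\Delta)$ rounds to compute an $\Omega(1/\Delta)$-approximation, even in unweighted regular bipartite graphs. Hence the $\log^2\beta$ term in the algorithm of Faour and Kuhn for graphs of arboricity $\beta$ is optimal up to a factor $\log\log\beta$. For $1/(\rho\Delta)$-approximations with $\log\Delta\le\rho\le\Delta^{1/\log^*\Delta}$, the dependence on the degree is exactly $\Theta(\log^2\Delta/\log\rho)$.

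For rounding itself, we prove that turning fractional values $p$ into integers, while keeping a $(1-\eps)$-fraction of a pairwise objective, takes $\Omega(\log^2(1/p)/\eps)$ rounds. For $\eps\ge p^{O(1)}$, this matches the rounding lemma of Faour, Ghaffari, Grunau, Kuhn, and Rozho\v{n} [SODA '23] up to a constant factor. It also gives a tight $\Omega(1/\eps)$ bound for cutting a $(1-\eps)/2$-fraction of the edges. The bounds hold on graphs with $\log^* n=\log^*\Delta+O(1)$. They follow from a form of round elimination that applies to deterministic algorithms with a global objective.
\end{abstract}

\section{Introduction and Related Work}\label{sec:intro}

In the \emph{maximum weight independent set (MWIS)} problem, we must select pairwise non-adjacent nodes of a node-weighted graph $G=(V,E)$ so that their total weight is as large as possible. The unit-weight case is the \emph{maximum cardinality independent set (MCIS)} problem. Approximating these problems within a factor linear in the maximum degree $\Delta$ is one of the simplest uses of randomness in distributed computing. It has therefore become a test case for derandomization. This paper determines, almost exactly, the price of that derandomization as a function of $\Delta$.

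We use the \LOCAL model~\cite{Lin92}. The $n$ nodes of $G$ are processors with distinct identifiers, and in each synchronous round they may send messages of any length to their neighbors. The \CONGEST model limits messages to $O(\log n)$ bits. Every node must decide whether it belongs to the output set. Our lower bounds hold even if the identifiers are exactly $1,\dots,n$, the nodes know $n$ and $\Delta$, and a proper $\Delta$-edge coloring is given. Input graphs need not be connected.

\subsection{Distributed Algorithms for Large Independent Sets}

If the nodes draw random priorities, the local minima form an independent set of expected weight $\sum_v w(v)/(\deg(v)+1)\ge w(V)/(\Delta+1)$. This is the Caro--Wei bound, and attaining it takes one round~\cite{BHR18}. Kawarabayashi, Khoury, Schild, and Schwartzman~\cite{KKSS20} obtained weight $\Omega(w(V)/\Delta)$ with high probability in $\operatorname{poly}(\log\log n)$ rounds, and they asked for fast deterministic algorithms. Faour et al.~\cite{FGG23} gave one that takes $O(\log^2\Delta+\log^* n)$ rounds.

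Faour and Kuhn~\cite{FK25} extended this to graphs of arboricity $\beta$. They compute an independent set of weight $(1-\eps)w(V)/(4\beta)$ in $O(\log^2(\beta/\eps)/\eps+\log(\beta/\eps)\log^* n)$ rounds. For constant $\eps$, they also reach a $(1-\eps)$-fraction of the Caro--Wei bound in $O(\log^3\Delta+\log^* n)$ rounds. Their lower bounds concern paths, and they leave open whether any dependence on $\beta$ or $\Delta$ is needed.

\subsection{Local Rounding}

All these deterministic algorithms round a fractional solution. Ghaffari, Kuhn, and Maus~\cite{GKM17} identified rounding as the central obstacle to distributed derandomization. Efficient methods were then developed for matching~\cite{Fis17}, for coloring~\cite{GK21}, and for general objectives that are sums of terms on one or two nodes~\cite{FGG23}. The general method is also a building block of the fast deterministic algorithms for maximal independent set (MIS) and network decomposition~\cite{GG23,GG24}.

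To round values of size $p$, the method performs $\log(1/p)$ steps in which values are doubled or set to zero. A step with relative loss $\theta$ takes $O(1/\theta)$ rounds, apart from a $\log^*$ term. The losses add up, so a total loss of $\eps$ costs about $\log^2(1/p)/\eps$ rounds. Ghaffari and Grunau~\cite{GG23} discuss this quadratic cost as a barrier. They argue informally that a single doubling step for matchings cannot be accelerated, and they use clustering to reduce the number of steps at a cost polylogarithmic in $n$. Such an argument does not exclude a faster algorithm that avoids doubling steps altogether.

\subsection{Lower Bounds}

For approximation factors of order $1/\Delta$ or worse, the only published lower bound we know of is $\Omega(\log^* n)$~\cite{CHW08,LW08,KKSS20}. G\"o\"os, Hirvonen, and Suomela~\cite{GHS13} give a general method for deterministic constant-time approximation, and Boudier et al.~\cite{BKM26} classify local optimization problems on directed cycles. The stronger lower bounds for other approximation tasks~\cite{KMW16,CL23} also apply to randomized algorithms. They cannot be used for a task that randomization solves in one round.

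Round elimination~\cite{BFH16,Bra19} gives strong deterministic lower bounds, for example for MIS and ruling sets~\cite{BBH21,BBKO22}. In its standard form, it finds one location at which a local constraint fails. This does not suffice here, because an approximation algorithm may do badly in some places and compensate elsewhere. Recent variants track average quantities on random inputs~\cite{BDO26,KS26}, but on random inputs our problems are easy.

\subsection{Our Contributions}\label{sec:contributions}

We write approximation factors as numbers at most one. All our lower bounds are for deterministic \LOCAL algorithms on unweighted graphs. They thus also hold in \CONGEST and for weighted problems.

\subsubsection{Approximating Independent Sets}

\begin{theorem}\label{thm:IS}
There are constants $c,C>0$ such that the following holds for every sufficiently large $\Delta$ and every even $n$ with $\ln\ln\ln n\ge C\ln^3\Delta$. Suppose that a deterministic $T$-round \LOCAL algorithm computes a $1/(\rho\Delta)$-approximation of MCIS in all $\Delta$-regular bipartite $n$-node graphs.
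\begin{enumerate}
\item[(a)] If $1\le\rho\le\Delta$, then $T\ge c\cdot\dfrac{\ln^2\Delta}{\ln\rho+\ln\ln\Delta}$.
\item[(b)] If $\rho=\Delta^k$ with $1\le k\le\ln\Delta$, then $T\ge c\cdot\dfrac{\ln\Delta}{\ln(k+1)}$.
\end{enumerate}
\end{theorem}

The smallest admissible $n$ has $\log^* n=\log^*\Delta+O(1)$, so $\log^* n$ terms cannot absorb these bounds. The graphs have arboricity at most $\Delta$ and independence number $n/2$. Therefore, obtaining weight $\Omega(w(V)/\beta)$ takes $\Omega(\log^2\beta/\log\log\beta)$ rounds, and obtaining a constant fraction of the Caro--Wei bound takes $\Omega(\log^2\Delta/\log\log\Delta)$ rounds. By part (b), even $n/\Delta^{100}$ independent nodes take $\Omega(\log\Delta)$ rounds to find.

The trade-off in part (a) is attained by the method of~\cite{FGG23} with a larger loss per step. We include the short proof.

\begin{theorem}\label{thm:upper}
Let $8\le\rho\le\Delta$. In graphs of maximum degree $\Delta$ with nonnegative integer weights bounded by $n^{O(1)}$, an independent set of weight at least $w(V)/(\rho\Delta)$ can be computed deterministically in $O\big(\frac{\log^2\Delta}{\log\rho}+\log\Delta\cdot\log^*\Delta+\log^* n\big)$ \CONGEST rounds.
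\end{theorem}

The dependence on $\Delta$ is thus $\Theta(\log^2\Delta/\log\rho)$ for $\log\Delta\le\rho\le\Delta^{1/\log^*\Delta}$. For constant $\rho$, a gap of $\log\log\Delta$ remains. Our hard graphs are also very large. As a function of $n$ alone, Theorem~\ref{thm:IS} raises the lower bound from $\Omega(\log^* n)$ to $(\log\log\log n)^{2/3-o(1)}$, and we do not know whether a bound polylogarithmic in $n$ holds.

\subsubsection{The Complexity of Local Rounding}

For rounding, there is no $\log\log$ gap. A very simple instance is already hard. On a $\Delta$-regular graph, define the utility and the cost of $\vec x\in[0,1]^V$ by
\[
\mathbf u(\vec x):=\sum_{v\in V}x_v,\qquad
\mathbf c(\vec x):=\frac1{p\Delta}\sum_{\{u,v\}\in E}x_ux_v .
\]
The vector with all entries $p$ has utility $pn$ and cost $pn/2$. The \emph{$(p,\eps)$-rounding problem} asks for $\vec y\in\{0,1\}^V$ with $\mathbf u(\vec y)-\mathbf c(\vec y)\ge(1-\eps)pn/2$. Independent coin flips achieve $pn/2$ in expectation without any communication.

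\begin{theorem}\label{thm:rounding}
There are constants $c,C>0$ such that the following holds. Let $0<p,\eps\le1/2$, let $\Delta\ge(p\eps)^{-4}$, and let $n$ be even with $\ln\ln\ln n\ge C\ln^2(1/p)\ln(\Delta)/\eps$. Every deterministic \LOCAL algorithm for $(p,\eps)$-rounding in $\Delta$-regular bipartite $n$-node graphs needs at least $c\ln^2(1/p)/\eps-1$ rounds.
\end{theorem}

The rounding lemma \cite[Lemma~2.5]{FGG23} solves this problem in $O\big(\frac1\eps\log^2\frac1{p\eps}+\log\frac1{p\eps}\cdot\log^* n\big)$ rounds. For $\eps\ge p^{O(1)}$, its main term is therefore optimal in $p$ and $\eps$ simultaneously. The case $p=1/2$ is a statement about cuts.

\begin{corollary}\label{cor:cut}
For $0<\eps\le1/2$, a deterministic \LOCAL algorithm needs $\Omega(1/\eps)-1$ rounds to compute a $(1-\eps)/2$-approximate maximum cut, even in regular bipartite graphs with $\log^* n=\log^*(1/\eps)+O(1)$.
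\end{corollary}
\begin{proof}
Let $p=1/2$ and $\Delta=\lceil(2/\eps)^4\rceil$. A set $S$ with indicator vector $\vec y$ cuts exactly $\Delta(\mathbf u(\vec y)-\mathbf c(\vec y))$ edges, and the maximum cut has $\Delta n/2$ edges. The task is thus the $(1/2,\eps)$-rounding problem, and Theorem~\ref{thm:rounding} applies.
\end{proof}

This matches the $O(1/\eps+\log^* n)$ upper bound of \cite[Lemma~2.3]{GK21}. Bamas and Esperet~\cite{BE19} had ruled out constant-round deterministic algorithms.

We next outline the proof. The intuition comes from the doubling method. A selected node must double its value $L=\log(1/p)$ times within $T$ rounds. Two typical neighbors then move in the same round about $L^2/T$ times. If an adversary can correlate simultaneous moves, the cost of their edge grows by a factor $\exp(\Omega(L^2/T))$. We obtain this factor for arbitrary algorithms in three steps.

First, the minimax theorem turns the global guarantee into a local one. If an algorithm achieves average value $\alpha$ on every graph, then neighbors can exchange locally computable payments after which \emph{every} node has value about $\alpha$. We call such a scheme a certificate. This step needs repeated identifiers, which a Ramsey argument removes.

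Second, we eliminate rounds from the certificate. A node that loses the last layer of its view chooses a distribution over the possible last layers, by a fixed-point argument. It sorts the resulting outputs by their mean and reports them as a function of one new random coordinate. All nodes share this coordinate, which is how their moves become correlated. The sorting is a discrete version of the Knothe--Rosenblatt quantile coupling. The error of the step is small because a single neighbor typically carries little information about the output. Khoury and Schild~\cite{KS26} use the same information inequality in their randomized lower bound for MIS.

Third, when no rounds remain, every node reports a function of about $T$ independent coordinates. The sorting forces a function of mean $p$ to put its mass where the centered coordinates sum to at least $\ln(1/p)$ on average. This is a large deviation with rate $\Omega(L^2/T)$ for $T\ge L$. All nodes therefore concentrate on the same unlikely event, which inflates the cost by the desired factor.

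\subsection{Mathematical Preliminaries and Notation}\label{sec:prelim}

We write $[k]:=\{1,\dots,k\}$ and $x_+:=\max\{x,0\}$. For $S\subseteq V$, let $E(S)$ be the set of edges inside $S$, and let $\val_\lambda(S):=|S|-\lambda|E(S)|$. With $0\ln0:=0$, define
\[
h(m):=m\ln(1/m),\qquad g(m):=m\ln(\ee/m),\qquad \kl(x):=x\ln x-x+1 .
\]
The functions $h$ and $g$ are concave, and $g$ increases from $0$ to $1$ on $[0,1]$. For $x\ge0$ and real $s$, we have $\kl(x)\ge sx-\ee^s+1$. Taking $s=0$ and $s=\pm\eta$ gives
\begin{equation}\label{eq:kl}
(|x-1|-\eta)_+\le\kl(x)/\eta\qquad(0<\eta\le1).
\end{equation}

For a bounded random variable $X\ge0$ with mean $m$, let $\Ent(X):=h(m)-\E\,h(X)$. We use the following standard facts (see, e.g., \cite[Chapter~4]{BLM13}). The functional $\Ent$ is convex and positively homogeneous, and hence subadditive. If $X\le1$, then $\Ent(X)\le h(m)$. For $m>0$, Jensen's inequality gives
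\begin{equation}\label{eq:gibbs}
\E[XY]-m\ln\E\,\ee^{Y}\ \le\ \Ent(X)\ \le\ m\ln\big(\E[X^2]/m^2\big)
\end{equation}
for every integrable $Y$. Finally, let $b_1,\dots,b_\Delta$ be independent. Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals, so $\sum_i\Ent(\E[X\mid b_i])\le\Ent(X)$. For $0\le X\le1$ with $\E X>0$, dividing by $\E X$ yields
\begin{equation}\label{eq:info}
\sum_{i=1}^\Delta\E\,\kl\!\left(\frac{\E[X\mid b_i]}{\E X}\right)\le\ln\frac1{\E X}.
\end{equation}

\subsection{Organization of the Paper}

Section~\ref{sec:general} proves a general bound on the value $\val_\lambda(S)$ that a deterministic algorithm can guarantee. Section~\ref{sec:applications} derives Theorems~\ref{thm:IS} and~\ref{thm:rounding} from it and then proves Theorem~\ref{thm:upper}. A standard random graph construction is deferred to Appendix~\ref{app:ID}.

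\section{Round Elimination for a Global Objective}\label{sec:general}

The factor by which the adversary inflates the cost is
\[
K_t(x):=\sup_{0\le\gamma<1}\ x^{-\gamma}\left(1+\frac{2\gamma^2}{1-\gamma}\right)^{-t}\qquad(x>0).
\]
It is nonincreasing in $x$ and at least one. For $L\ge0$ and $0\le\gamma<1$, it satisfies
\begin{equation}\label{eq:K}
K_t(\ee^{-L})\ge\exp\left(\frac{L^2}{2L+8t}\right)
\qquad\text{and}\qquad
K_t(x)\ge x^{-\gamma}\left(\frac{1-\gamma}2\right)^{t}.
\end{equation}
For the first bound, take $\gamma=L/(L+4t)$ and use $1+s\le\ee^s$. For the second, use $1-\gamma+2\gamma^2\le2$. The goal of this section is the following theorem.

\begin{theorem}\label{thm:general}
There is a constant $C_0$ such that the following holds. Let $\Delta\ge2$ and $t\ge1$ be integers, let $0<\lambda\le1$ and $0<\xi,\delta\le1/2$, and assume that $\kappa:=20\lambda t^2/\xi\le1$. Define
\begin{equation}\label{eq:Gamma}
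\Gamma:=\sup_{0\le m\le1}\left[m+\kappa\,g(m)-\frac{(1-\xi)\lambda\Delta}{2}\,m^2K_t(m+\delta)\right].
\end{equation}
Let $n$ be even with $\ln\ln\ln n\ge C_0\,t\ln(\Delta/\delta)$. For every deterministic \LOCAL algorithm that outputs a node set $S$ within $t-1$ rounds, there is a $\Delta$-regular bipartite graph with identifiers $1,\dots,n$ on which $\val_\lambda(S)\le(\Gamma+3\delta)n$.
\end{theorem}

We fix these parameters for the whole section. Note that $\Gamma\ge0$, by taking $m=0$.

\subsection{Views}

We first replace identifiers by symbols from a finite set $W$. Symbols may repeat, but only far apart. This is enforced by an \emph{ID graph}, a device from~\cite{BCG22}. We need a version with a mixing property.

\begin{lemma}\label{lem:ID}
For $0<\sigma\le\Delta^{-2}$, there are edge-disjoint simple graphs $H_1,\dots,H_\Delta$ on a common nonempty vertex set $W$ of size at most $(\Delta/\sigma)^{O(t)}$ with the following properties.
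\begin{enumerate}
\item[(i)] Their union has no cycle of length at most $2t$.
\item[(ii)] No $H_i$ has an isolated vertex.
\item[(iii)] For each $i$, there is a function $\pi_i:W^2\to\mathbb R_{\ge0}$, supported on pairs adjacent in $H_i$, such that all $x,x':W\to[-1,1]$, with averages $\bar x$ and $\bar x'$, satisfy
\[
\Big|\sum_{u,v\in W}\pi_i(u,v)\,x(u)\,x'(v)-\bar x\,\bar x'\Big|\le\sigma .
\]
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:ID}. We fix such graphs for $\sigma:=\delta^3/(100\Delta^2)$.

Let $\mathbb T$ be the infinite $\Delta$-regular tree, with its edges properly colored by $[\Delta]$. Let $o$ be its root, and let $o_i$ be the neighbor of $o$ along color $i$. A map from a subtree of $\mathbb T$ to $W$ is \emph{valid} if it sends each edge of color $i$ to an edge of $H_i$. An \emph{$r$-view} is a valid map on the ball of radius $r$ around $o$. A valid map on any other ball of radius $r$ is also regarded as an $r$-view, via the unique color-preserving automorphism that moves the center to $o$.

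For an $r$-view $A$ with $r\ge1$, let $A^-$ and $A^i$ be the $(r-1)$-views that it induces around $o$ and $o_i$. We call $A$ an \emph{extension} of $A^-$. Two $r$-views $a,b$ are \emph{$i$-adjacent} if some valid map induces $a$ around $o$ and $b$ around $o_i$. This relation is symmetric, and it implies $a(o)\ne b(o)$. The $0$-views are the elements of $W$, and for them it is adjacency in $H_i$. For $1\le r\le t$, views have three properties.
\begin{enumerate}
\item[(V1)] Every $r$-view is injective.
\item[(V2)] For an $(r-1)$-view $a$, the set $\mathcal B_i(a)$ of views that are $i$-adjacent to $a$ is nonempty. The map $A\mapsto(A^1,\dots,A^\Delta)$ is a bijection from the extensions of $a$ to $\prod_i\mathcal B_i(a)$.
\item[(V3)] Two $r$-views $A,B$ are $i$-adjacent if and only if $A^i=B^-$ and $B^i=A^-$.
\end{enumerate}
For (V1), a path in the ball is mapped to a non-backtracking walk of length at most $2t$, and by (i) such a walk cannot be closed. For (V2), use (ii) and the fact that each node at distance $r$ from $o$ is at distance $r-1$ from exactly one $o_i$. For (V3), the balls of radius $r$ around $o$ and $o_i$ intersect in the union of the two balls of radius $r-1$.

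\subsection{Labels and Certificates}

Every eliminated round contributes one random coordinate, which we now define. For integers $y\ge0$, let $u_y:=(1-1/\ee)\ee^{-y}$, and let $u_{-1}:=1$. Define a step function $z$ on $(0,1]$ by
\[
z(u):=y\quad\text{for }u\in(u_{y+1},u_y],\qquad y\in\mathcal Y:=\{-1,0,1,\dots\}.
\]
We view $z$ as a random variable on $(0,1]$ with the uniform measure. The probabilities $q_y:=\Pr[z=y]$ are $q_{-1}=1/\ee$ and $q_y=(1-1/\ee)^2\ee^{-y}$ for $y\ge0$.

\begin{lemma}\label{lem:z}
The variable $z$ has the following properties.
\begin{enumerate}
\item[(a)] $\E[Xz]\ge\Ent(X)$ for every nonincreasing $X:(0,1]\to\mathbb R_{\ge0}$ with finitely many values.
\item[(b)] $\E\,\ee^{\gamma z}\le1+2\gamma^2/(1-\gamma)$ for $0\le\gamma<1$.
\item[(c)] $\sum_y\sqrt{q_y}\le\ee$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $s\in[u_{y+1},u_y]$, we have $\int_0^s z=ys+\ee^{-y-1}$. Indeed, these linear pieces have the correct slopes, agree at the breakpoints, and tend to zero as $s\to0$. In particular, $\E z=0$. The piece with slope $y$ is the tangent of the concave function $h$ at $\ee^{-y-1}$. Hence $\int_0^sz\ge h(s)=\Ent(\one_{(0,s]})$ for all $s$. The function $X$ in (a) is almost everywhere a nonnegative combination of such indicators, so (a) follows from subadditivity and homogeneity.

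For $0\le s<1$, we have $\Pr[|z|>s]=1-q_0\le2/\ee$. For $s\ge1$, we have $\Pr[|z|>s]=u_{\lfloor s\rfloor+1}\le\ee^{-s}$. Thus $\Pr[|z|>s]\le2\ee^{-s}$ for all $s\ge0$, and $\E|z|^k\le2\cdot k!$. Expanding the exponential and using $\E z=0$ gives (b). The sum in (c) equals $1+2\ee^{-1/2}$.
\end{proof}

Let $\Omega_j:=\mathcal Y^j$ carry the product of $j$ copies of the distribution $(q_y)$, and let $Z_j(\omega)$ be the sum of the coordinates of $\omega\in\Omega_j$. For functions on $\Omega_j$, write $\ip f{f'}:=\E[ff']$.

\begin{definition}[Label]
A \emph{$j$-label} is a function $f:\Omega_j\to[0,1]$ with $\ip f{Z_j}\ge h(\E f)$.
\end{definition}

The space $\Omega_0$ is a single point and $Z_0=0$. The $0$-labels are therefore $0$ and $1$, the possible outputs of a node. Next, let
\[
\eta:=\frac{\xi}{4t},\qquad \lambda_j:=(1-2\eta)^{2j}\lambda,\qquad \kappa_j:=\frac{5\lambda j}{\eta}.
\]
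Then $\lambda_t\ge(1-\xi)\lambda$ and $\kappa_t=\kappa$.

\begin{definition}[Certificate]
For $0\le j\le t$, a \emph{$j$-certificate of value $\alpha$} assigns to every $(t-j)$-view $a$ a $j$-label $f_a$, with mean $m_a:=\E f_a$, and real numbers $\phi_{a,1},\dots,\phi_{a,\Delta}$, such that
\begin{align}
m_a+\kappa_j\,g(m_a)+\sum_{i=1}^\Delta\phi_{a,i}&\ge\alpha&&\text{for all }a,\tag{N}\\
\phi_{a,i}+\phi_{b,i}&\le-\lambda_j\ip{f_a}{f_b}&&\text{for all $i$ and all $i$-adjacent }a,b.\tag{E}
\end{align}
\end{definition}

One can think of $\phi_{a,i}$ as a payment, possibly negative, that a node receives on its edge of color $i$. Condition (E) says that the two endpoints together pay the cost of their edge. Condition (N) says that every node ends up with at least $\alpha$.

\subsection{Eliminating One Round}

\begin{lemma}\label{lem:step}
Let $0\le j<t$. If there is a $j$-certificate of value $\alpha$, then there is a $(j+1)$-certificate of value $\alpha$.
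\end{lemma}
\begin{proof}
We use $A,B$ for $(t-j)$-views and $a,b$ for $(t-j-1)$-views. Let $(f_A,\phi_{A,i})$ be the given certificate, and let $\mathcal F$ be the set of all functions $\Omega_j\to[0,1]$.

\emph{Payments as functions of the label.} For $i$-adjacent $a,b$, we define a bounded function $\psi_{a,i,b}:\mathcal F\to\mathbb R$. Fix a linear order on $W$. If $a(o)<b(o)$, set
\begin{align*}
\psi_{a,i,b}(f)&:=\min\big\{-\phi_{B,i}-\lambda_j\ip f{f_B}\ :\ B^-=b,\ B^i=a\big\},\\
\psi_{b,i,a}(f')&:=\inf\big\{-\psi_{a,i,b}(f)-\lambda_j\ip f{f'}\ :\ f\in\mathcal F\big\}.
\end{align*}
The minimum is over a nonempty set by (V2). For all $i$-adjacent $a,b$, all $f,f'\in\mathcal F$, and all $A$, we have
\begin{align}
\psi_{a,i,b}(f)+\psi_{b,i,a}(f')&\le-\lambda_j\ip f{f'},\label{eq:psi-edge}\\
\psi_{A^-,i,A^i}(f_A)&\ge\phi_{A,i}.\label{eq:psi-node}
\end{align}
Inequality \eqref{eq:psi-edge} holds by definition. For a function of the first kind, \eqref{eq:psi-node} follows from (V3) and (E). For a function of the second kind, it holds because $-\psi_{a,i,b}(f)\ge\phi_{B,i}+\lambda_j\ip f{f_B}$ for every $f$ and every $B$ with $B^-=b$ and $B^i=a$.

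Each function $\psi$ of either kind is an infimum of affine functions $f\mapsto\mathrm{const}-\lambda_j\ip f{f''}$ with $f''\in\mathcal F$. It is therefore concave, and
\begin{equation}\label{eq:psi-lip}
\psi(f)\le\psi(f')+\lambda\,\E(f'-f)_+\qquad(f,f'\in\mathcal F).
\end{equation}

\emph{Candidate labels.} Fix $a$. List its extensions $A$ in a fixed order of nonincreasing $m_A$. Let $\nu=(\nu_1,\dots,\nu_\Delta)$, where $\nu_i$ is a probability distribution on $\mathcal B_i(a)$. Divide $(0,1]$ into consecutive intervals, one for each extension in the listed order, where the interval of $A$ has length $\prod_i\nu_i(A^i)$. This defines a random extension $A$ on the same probability space as $z$. By (V2), the views $A^1,\dots,A^\Delta$ are independent, with distributions $\nu_1,\dots,\nu_\Delta$. Define
\[
F^\nu_y:=\E[f_A\mid z=y]\in\mathcal F,\qquad F^\nu(\omega,y):=F^\nu_y(\omega).
\]
Then $F^\nu$ is a function $\Omega_{j+1}\to[0,1]$ with mean $m:=\E\,m_A$. Since $m_A$ is nonincreasing on $(0,1]$, Lemma~\ref{lem:z}(a) gives
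\[
\ip{F^\nu}{Z_{j+1}}=\E\ip{f_A}{Z_j}+\E[m_Az]\ge\E\,h(m_A)+\Ent(m_A)=h(m).
\]
Thus $F^\nu$ is a $(j+1)$-label for every $\nu$.

\emph{Choosing the distribution.} For $b\in\mathcal B_i(a)$, let
\[
\Psi^\nu_i(b):=\sum_yq_y\,\psi_{a,i,b}\big((1-2\eta)F^\nu_y\big).
\]
The endpoints of the intervals depend continuously on $\nu$, and hence so does every $F^\nu_y$. By \eqref{eq:psi-lip} and the boundedness of $\psi_{a,i,b}$, the value $\Psi^\nu_i(b)$ is continuous in $\nu$. Map $\nu$ to the set of all $\nu'$ in which each $\nu'_i$ is supported on the minimizers of $\Psi_i^\nu$. This correspondence has nonempty convex values and a closed graph. By Kakutani's theorem, it has a fixed point $\nu$. For this $\nu$, define the new label and payments of $a$ by
\begin{equation}\label{eq:new}
f_a:=F^\nu,\qquad \phi_{a,i}:=\min_{b\in\mathcal B_i(a)}\Psi^\nu_i(b)=\E\,\Psi^\nu_i(A^i).
\end{equation}

\emph{The edge condition.} Let $a,b$ be $i$-adjacent. By the minimum in \eqref{eq:new} and by \eqref{eq:psi-edge},
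\begin{align*}
\phi_{a,i}+\phi_{b,i}
&\le\sum_yq_y\Big[\psi_{a,i,b}\big((1-2\eta)f_a(\cdot,y)\big)+\psi_{b,i,a}\big((1-2\eta)f_b(\cdot,y)\big)\Big]\\
&\le-(1-2\eta)^2\lambda_j\ip{f_a}{f_b}=-\lambda_{j+1}\ip{f_a}{f_b}.
\end{align*}

\emph{The node condition.} Fix $a$ and its fixed point $\nu$, and drop $\nu$ from the notation. Averaging (N) over the random extension, and using \eqref{eq:psi-node} and the concavity of $g$, we get
\[
m+\kappa_j\,g(m)+\sum_i\E\,\psi_{a,i,A^i}(f_A)\ge\alpha .
\]
It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\sum_i\E\,\psi_{a,i,A^i}(f_A)\le\sum_i\phi_{a,i}+\frac{5\lambda}\eta\,g(m).
\end{equation}

Fix $i$ and $b$ with $\nu_i(b)>0$, and write $\psi:=\psi_{a,i,b}$. We measure the effect of conditioning on $A^i=b$ by the ratios
\[
P_y:=\frac{\Pr[z=y\mid A^i=b]}{q_y},\qquad
Q_y(\omega):=\frac{\E[\one_{z=y}\,f_A(\omega)\mid A^i=b]}{q_yF_y(\omega)},
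\]
where $Q_y(\omega):=1$ if $F_y(\omega)=0$. We claim that
\begin{equation}\label{eq:claim}
\E[\psi(f_A)\mid A^i=b]\le\Psi_i(b)+\frac\lambda\eta\sum_yq_y\,\E_\omega\Big[F_y(\omega)\big(\kl(P_y)+\kl(Q_y(\omega))\big)\Big].
\end{equation}
Adding a constant to $\psi$ changes both sides equally, so assume that $\psi(0)=0$. Then $\psi\le0$ by \eqref{eq:psi-lip}. Since $Q_yF_y\le P_y$, the function $G_y:=Q_yF_y/\max\{1,P_y\}$ belongs to $\mathcal F$. If $P_y>0$, then
\[
\E[\one_{z=y}\,\psi(f_A)\mid A^i=b]\le q_yP_y\,\psi(Q_yF_y/P_y)\le q_y\,\psi(G_y).
\]
The first inequality is Jensen's. The second uses concavity and $\psi(0)=0$ if $P_y\le1$, and it uses $\psi\le0$ if $P_y>1$. If $P_y=0$, the two outer expressions are both zero.

Next, we have $1-Q_y/\max\{1,P_y\}\le|P_y-1|+|Q_y-1|$ pointwise. With \eqref{eq:kl}, this gives
\[
\big((1-2\eta)F_y-G_y\big)_+\le\frac1\eta F_y\big(\kl(P_y)+\kl(Q_y)\big).
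\]
Applying \eqref{eq:psi-lip} with $f=G_y$ and $f'=(1-2\eta)F_y$, and summing over $y$, proves \eqref{eq:claim}.

We now average \eqref{eq:claim} over $b\sim\nu_i$ and sum over $i$. By \eqref{eq:new}, the terms $\Psi_i(b)$ contribute $\sum_i\phi_{a,i}$. To the other terms, apply \eqref{eq:info} with the independent variables $A^1,\dots,A^\Delta$, once for $X=\one_{z=y}$ and once for $X=\one_{z=y}f_A(\omega)$. Their total is at most $\lambda/\eta$ times
\[
\sum_yq_y\,\E_\omega\Big[F_y(\omega)\Big(\ln\frac1{q_y}+\ln\frac1{q_yF_y(\omega)}\Big)\Big]
=\E\,h(F)+4\,\E\big[F\ln q_y^{-1/2}\big].
\]
On the right, the expectations are over $(\omega,y)\in\Omega_{j+1}$. By concavity, $\E\,h(F)\le h(m)\le g(m)$. By \eqref{eq:gibbs} and Lemma~\ref{lem:z}(c),
\[
\E\big[F\ln q_y^{-1/2}\big]\le\Ent(F)+m\ln\sum_y\sqrt{q_y}\le h(m)+m=g(m).
\]
This proves \eqref{eq:goal}.
\end{proof}

\subsection{Certificates without Communication}

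After $t$ applications of Lemma~\ref{lem:step}, labels and payments depend only on the symbol of a node. We can now bound the value by averaging over symbols whose labels have similar means.

\begin{lemma}\label{lem:zero}
There is no $t$-certificate of value $\Gamma+\delta$, and hence no $0$-certificate of that value.
\end{lemma}
\begin{proof}
The second statement follows from the first by Lemma~\ref{lem:step}. Suppose that $(f_v,\phi_{v,i})_{v\in W}$ is a $t$-certificate of value $\Gamma+\delta$.

By (E), the symbols $v$ with $\phi_{v,i}>0$ form an independent set of $H_i$. By Lemma~\ref{lem:ID}(iii), this set has density at most $\sqrt\sigma\le1/(10\Delta)$ in $W$. Thus at least half of all symbols have $\phi_{v,i}\le0$ for every $i$. For these symbols, (N) implies $\phi_{v,i}\ge-2$, because $m_v+\kappa g(m_v)\le2$ and $\Gamma\ge0$.

Divide $[0,1]$ into at most $2/\delta$ intervals of length at most $\delta$. We obtain a set $X\subseteq W$ of density $d\ge\delta/4$ on which all payments lie in $[-2,0]$ and all means $m_v$ lie in one interval. Let $f$, $m$, and $\phi_i$ be the averages of $f_v$, $m_v$, and $\phi_{v,i}$ over $X$. We first show that
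\begin{equation}\label{eq:norm}
\ip ff\ge m^2K_t(m+\delta).
\end{equation}
We may assume $m>0$. Each $f_v$ is a $t$-label, and $m_v\le m+\delta$ on $X$. Hence $\ip f{Z_t}\ge m\ln\frac1{m+\delta}$. Applying \eqref{eq:gibbs} to $f$ and $Y=\gamma Z_t$, and using Lemma~\ref{lem:z}(b), gives
\[
\ln\frac{\ip ff}{m^2}\ge\gamma\ln\frac1{m+\delta}-t\ln\left(1+\frac{2\gamma^2}{1-\gamma}\right)
\]
for all $0\le\gamma<1$. This is \eqref{eq:norm}.

Now sum (E) over pairs in $X$ with weights $\pi_i$. Apply Lemma~\ref{lem:ID}(iii) to each of the three terms, with all functions set to zero outside $X$. For the inner product, apply it separately for each $\omega$. We obtain
\[
0\ge\sum_{u,v\in X}\pi_i(u,v)\big(\phi_{u,i}+\phi_{v,i}+\lambda_t\ip{f_u}{f_v}\big)
\ge d^2\big(2\phi_i+\lambda_t\ip ff\big)-5\sigma .
\]
Since $5\sigma\Delta/(2d^2)\le40\sigma\Delta/\delta^2<\delta$, it follows that $\sum_i\phi_i<\delta-\lambda_t\Delta\ip ff/2$. Averaging (N) over $X$ and using \eqref{eq:norm} now yields the contradiction
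\[
\Gamma+\delta\le m+\kappa\,g(m)+\sum_i\phi_i
<m+\kappa\,g(m)-\frac{(1-\xi)\lambda\Delta}2m^2K_t(m+\delta)+\delta\le\Gamma+\delta.\qedhere
\]
\end{proof}

\subsection{Constructing the Hard Graph}

A \emph{rule} is a map $\tau$ from $(t-1)$-views to $\{0,1\}$. Consider a $\Delta$-regular graph with a proper edge coloring by $[\Delta]$ and an arbitrary assignment of symbols from $W$ to its nodes. Following edge colors from a node $u$ and reading the symbols defines a map from $\mathbb T$ to $W$. If its restriction to the ball of radius $r$ is valid, we say that $u$ \emph{sees} this $r$-view. A node set $S$ \emph{follows} $\tau$ if every node that sees a $(t-1)$-view $a$ belongs to $S$ exactly when $\tau(a)=1$.

Let $R\le|W|^{\Delta^{t+1}}$ be the number of $t$-views, and define
\[
\Lambda:=\Delta^{t+1},\qquad s_0:=\lceil2\Delta\Lambda R/\delta\rceil,\qquad s:=2\Delta s_0 .
\]
The next proof obtains a distribution on views by duality. It then realizes that distribution by matching half-edges of opposite types, as in the configuration model of Bordenave and Caputo~\cite{BC15}.

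\begin{lemma}\label{lem:graph}
For every rule $\tau$, there is a simple $\Delta$-regular bipartite graph on $s$ nodes, with a proper $\Delta$-edge coloring and an assignment of symbols, in which every set $S$ that follows $\tau$ has $\val_\lambda(S)\le(\Gamma+2\delta)s$.
\end{lemma}
\begin{proof}
\emph{Duality.} For a $t$-view $A$, define
\[
\val(A):=\tau(A^-)\Big(1-\frac\lambda2\sum_i\tau(A^i)\Big).
\]
A \emph{type} is a triple $(i,a,b)$, where $a$ and $b$ are $i$-adjacent $(t-1)$-views. A \emph{transfer} is a map $J$ from types to $[-\Lambda,\Lambda]$ with $J(i,a,b)=-J(i,b,a)$. Let
\[
U_J(A):=\val(A)+\sum_iJ(i,A^-,A^i).
\]
Suppose that some transfer has $U_J(A)\ge\Gamma+\delta$ for all $A$. Then, by (V3),
\[
f_A:=\tau(A^-),\qquad\phi_{A,i}:=J(i,A^-,A^i)-\frac\lambda2\tau(A^-)\tau(A^i)
\]
is a $0$-certificate of value $\Gamma+\delta$, contrary to Lemma~\ref{lem:zero}. By the minimax theorem, there is therefore a distribution $\mu$ on $t$-views with $\max_J\E_\mu U_J\le\Gamma+\delta$.

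Round each probability of $\mu$ up or down to a multiple of $1/s_0$, keeping the total equal to one. Since $|U_J|\le2\Delta\Lambda$, this changes each $\E_\mu U_J$ by at most $\delta$. For the rounded distribution, let $\mu(i,a,b)$ be the probability that $A^-=a$ and $A^i=b$, and let
\[
\iota:=\sum_{(i,a,b)}\big(\mu(i,a,b)-\mu(i,b,a)\big)_+ .
\]
Maximizing separately over each pair of opposite types gives
\begin{equation}\label{eq:dual}
\E_\mu\val(A)+\Lambda\iota=\max_J\E_\mu U_J\le\Gamma+2\delta .
\end{equation}

\emph{The graph.} For every $t$-view $A$, create $s_0\mu(A)$ left nodes and equally many right nodes. Each such node $u$ has the \emph{intended view} $A_u:=A$ and the symbol $A(o)$. It has one half-edge of each color $i$, of type $(i,A^-,A^i)$. For every type $(i,a,b)$, match as many left half-edges of this type as possible to right half-edges of type $(i,b,a)$. Call these edges \emph{good}. Exactly $s_0\iota$ left half-edges remain. Match them arbitrarily to the remaining right half-edges of the same color, and call these edges \emph{bad}.

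To remove parallel edges, replace each node by $\Delta$ copies indexed by $\mathbb Z_\Delta$. Replace each edge of color $i$ by the $\Delta$ edges that join left copy $x$ to right copy $x+i$. The result is a simple $\Delta$-regular bipartite graph with $s$ nodes and $s\iota/2$ bad edges.

\emph{The value.} Call a node \emph{clean} if no walk of length at most $t$ from it uses a bad edge. Each bad edge spoils at most $2\Delta^t$ nodes, so at most $\Delta^ts\iota$ nodes are not clean. Across a good edge $\{u,v\}$ of color $i$, we have $A_u^i=A_v^-$. By induction on $r\le t$, a node $u$ whose walks of length at most $r$ use only good edges sees the restriction of $A_u$ to radius $r$. In particular, a clean node $u$ sees $A_u$, and its neighbor along color $i$ sees $A_u^i$.

Write $\val_\lambda(S)=\sum_u\one_{u\in S}\big(1-\frac\lambda2|N(u)\cap S|\big)$, where $N(u)$ is the set of neighbors of $u$. The term of a clean node equals $\val(A_u)$. The term of any other node is at most $1\le\val(A_u)+\Delta$. Hence $\val_\lambda(S)\le s\,\E_\mu\val(A)+\Delta^{t+1}s\iota$, and \eqref{eq:dual} completes the proof.
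\end{proof}

It remains to pass from symbols to distinct identifiers. The use of Ramsey arguments for this purpose goes back to Naor and Stockmeyer~\cite{NS95}. Because views are injective, a partite version suffices. This keeps $n$ bounded by a tower of constant height.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix $n$ and the algorithm, and use edge colors as port numbers. Let
\[
M:=|W|\,s^2\,2^{Rs^{|W|}} .
\]
Take any $|W|M$ identifiers and divide them into blocks $(D_v)_{v\in W}$ of size $M$. A \emph{transversal} picks one identifier from every block. Each transversal defines a rule as follows. Given a $(t-1)$-view, replace each symbol by its chosen identifier. By (V1), this gives a tree with distinct identifiers. The rule returns the output of the algorithm at a node with this neighborhood, or $0$ if no input has such a node.

There are at most $2^R$ rules, so some rule $\tau$ is defined by at least a $2^{-R}$-fraction of the transversals. Draw $s$ independent uniform identifiers from every block. We claim that, with probability at least $2^{-Rs^{|W|}}$, all transversals formed from the drawn identifiers define $\tau$. To see this, start with one draw per block and raise the number of draws to $s$, one block at a time. Conditioned on the other blocks, the events for the $s$ draws are independent and equally likely. By Jensen's inequality, the new success probability is at least the $s$-th power of the previous one. This proves the claim.

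Some identifier is drawn twice with probability at most $|W|\binom s2/M<2^{-Rs^{|W|}}$. There are therefore sets $D'_v\subseteq D_v$ of size $s$ all of whose transversals define $\tau$. Take the graph of Lemma~\ref{lem:graph} for $\tau$, and give the nodes with symbol $v$ distinct identifiers from $D'_v$. If a node sees a $(t-1)$-view, then by (V1) it observes a tree whose identifiers extend to a transversal of these sets. The output of the algorithm thus follows $\tau$, and its value on this graph is at most $(\Gamma+2\delta)s$.

Repeat the construction as long as at least $|W|M+2\Delta$ identifiers in $[n]$ are unused. Each repetition uses $s$ of them. The number left at the end is even, at least $2\Delta$, and less than $|W|M+2\Delta$. Place an arbitrary properly edge-colored $\Delta$-regular bipartite graph on them, and take the disjoint union of all the graphs.

Both $|W|$ and $\ln s$ are at most $(\Delta/\delta)^{O(t)}$, and hence so is $\ln\ln M$. For a sufficiently large constant $C_0$, we therefore have $|W|M+2\Delta\le\delta n$. The total value is at most $(\Gamma+2\delta)n+\delta n$.
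\end{proof}

\section{Bounds for Independent Sets and Rounding}\label{sec:applications}

\subsection{Lower Bound for Independent Sets}

An independent set $I$ has $\val_\lambda(I)=|I|$ for every $\lambda$. We may thus choose $\lambda$ small enough to control the error term in \eqref{eq:Gamma}. This choice is the source of the $\log\log\Delta$ term in Theorem~\ref{thm:IS}.

\begin{lemma}\label{lem:IS}
Let $\Delta$, $t$, $\delta$, and $n$ be as in Theorem~\ref{thm:general}, and assume that
\begin{equation}\label{eq:condition}
m\,K_t(2m)\ge\frac{320\,t^2\ln(\ee/\delta)}{\Delta}\qquad\text{for all }m\in[\delta,1].
\end{equation}
Then every deterministic $(t-1)$-round independent set algorithm selects at most $5\delta n$ nodes in some $\Delta$-regular bipartite $n$-node graph.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:general} with $\xi:=1/2$ and $\lambda:=1/(40t^2\ln(\ee/\delta))$, so that $\kappa=1/\ln(\ee/\delta)$. For $m\le\delta$, the expression in \eqref{eq:Gamma} is at most $\delta+\kappa g(\delta)=2\delta$. For $m\ge\delta$, we have $\kappa g(m)\le m$. The expression is then at most $2m-\frac{\lambda\Delta}4m^2K_t(2m)$, which is nonpositive by \eqref{eq:condition}. Thus $\Gamma\le2\delta$.
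\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:IS}]
The algorithm must always select at least $n/(2\rho\Delta)$ nodes. Set $\delta:=1/(12\rho\Delta)$, so that this number exceeds $5\delta n$. By Lemma~\ref{lem:IS}, it suffices to verify \eqref{eq:condition} for a value $t$ of the claimed order, since then $T\ge t$. Both choices of $t$ below satisfy $t\ge1$ and $t\ln(\Delta/\delta)=O(\ln^3\Delta)$, so the assumption on $n$ suffices.

\emph{Part (b).} Let $t:=\lfloor\ln\Delta/(4\ln(8k+8))\rfloor$ and $\gamma:=1-1/(4k+4)$. For $m\ge\delta=\Delta^{-k-1}/12$, the second bound in \eqref{eq:K} gives
\[
m\,K_t(2m)\ge\tfrac12\,\delta^{1-\gamma}(8k+8)^{-t}\ge\tfrac14\,\Delta^{-1/2}.
\]
The right-hand side of \eqref{eq:condition} is $O(\ln^4\Delta/\Delta)$, so the condition holds for large $\Delta$.

\emph{Part (a).} For $\rho\ge\Delta^{1/10}$, the claim follows from part (b) with $k=1$. Otherwise, let
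\[
\ell:=\ln\rho+6\ln\ln\Delta,\qquad t:=\left\lfloor\frac{\ln^2\Delta}{64\,\ell}\right\rfloor .
\]
For large $\Delta$, we have $\ell\le\frac18\ln\Delta$, and the right-hand side of \eqref{eq:condition} is at most $\ln^6\Delta/(12\Delta)=\delta\ee^\ell$. If $2m\ge\Delta^{-1/2}$, the condition holds because $K_t\ge1$. If $2m<\Delta^{-1/2}$, the first bound in \eqref{eq:K} with $L=\frac12\ln\Delta$ gives
\[
\ln K_t(2m)\ge\frac{\ln^2\Delta}{4\ln\Delta+32t}\ge\ell,
\]
since both terms of the denominator are at most $\ln^2\Delta/(2\ell)$. Hence $mK_t(2m)\ge\delta\ee^\ell$, as required.
\end{proof}

\subsection{Lower Bound for Local Rounding}

In the rounding problem, the degree can be much larger than $1/p$. The error term is then negligible.

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
Let $c:=240^{-2}$, and suppose that an algorithm solves the problem in $t-1$ rounds, where $1\le t\le c\ln^2(1/p)/\eps$. Apply Theorem~\ref{thm:general} with
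\[
\lambda:=\frac1{p\Delta},\qquad\xi:=\frac\eps{10},\qquad\delta:=\frac{\eps p}{100}.
\]
Since $p\ln^2(1/p)\le1$, we have $t\le c/(p\eps)$. Thus $\kappa=200t^2/(\eps p\Delta)\le200c^2\eps p\le\delta$. Since $1/\delta\le100\Delta$, the assumption on $n$ suffices for a large constant $C$. Writing $m=px$, the expression in \eqref{eq:Gamma} is at most
\[
\delta+\frac p2\,\Phi(x),\qquad\text{where}\quad\Phi(x):=2x-(1-\xi)\,x^2K_t(px+\delta).
\]
We show that $\Phi(x)\le1-1.2\eps$. If $x\ge1.9$, then $\Phi(x)\le2x-0.95x^2<0.4\le1-1.2\eps$.

If $x<1.9$, then $px+\delta\le1.905p\le\ee^{-L}$ for $L:=\ln(1/p)/15$. Here we used $p\le1/2$ and $1.905\le2^{14/15}$. The assumption $t\ge1$ implies $\eps^2\le\eps\le c\ln^2(1/p)$. By \eqref{eq:K},
\[
\ln K_t(px+\delta)\ge\min\left\{\frac L4,\frac{L^2}{16t}\right\}
\ge\min\left\{\frac{\eps}{60\sqrt c},\frac\eps{3600c}\right\}=4\eps .
\]
Therefore $(1-\xi)K_t(px+\delta)\ge(1-\eps/10)(1+4\eps)\ge1+3.7\eps$. Since $\eps\le1/2$, we get
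\[
\Phi(x)\le2x-(1+3.7\eps)x^2\le\frac1{1+3.7\eps}\le1-1.2\eps .
\]
It follows that $\Gamma+3\delta\le(1-1.2\eps)p/2+4\delta<(1-\eps)p/2$. The indicator vector $\vec y$ of $S$ has $\mathbf u(\vec y)-\mathbf c(\vec y)=\val_\lambda(S)$, so the algorithm fails on the graph of Theorem~\ref{thm:general}.
\end{proof}

\subsection{Upper Bound}

We use the following special case of a result of Ghaffari and Kuhn.

\begin{lemma}[{\cite[Lemma~2.3]{GK21}}]\label{lem:defective}
Consider a graph with nonnegative edge weights and a proper $q$-coloring, and let $k\ge1$ be an integer. In $O(k+\log^* q)$ deterministic rounds with $O(\log q)$-bit messages, one can compute a $k$-coloring whose monochromatic edges have at most a $2/k$-fraction of the total edge weight.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Compute a proper $O(\Delta^2)$-coloring in $O(\log^* n)$ rounds~\cite{Lin92}. Give each edge $\{u,v\}$ the weight $c_{uv}:=\min\{w(u),w(v)\}$, and let $c(S)$ be the total weight of $E(S)$. Define
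\[
r:=\lfloor\log_2(\rho\Delta)\rfloor-1,\qquad
\theta:=\frac{\ln(\rho/4)}r,\qquad
\zeta_j:=\frac1\Delta\left(\frac2{1+\theta}\right)^j .
\]
Then $\theta\le1$ and $\zeta_r\ge\frac\rho4\ee^{-\theta r}=1$. We compute sets $V=S_0\supseteq\dots\supseteq S_r$ with
\begin{equation}\label{eq:invariant}
w(S_j)-\zeta_j\,c(S_j)\ge2^{-j-1}w(V).
\end{equation}
For $j=0$, this holds because $c(V)\le\Delta w(V)/2$.

Given $S_j$, apply Lemma~\ref{lem:defective} to $G[S_j]$ with $k=\lceil8/\theta\rceil$. Let $E'$ be the set of edges of $G[S_j]$ that are not monochromatic, and consider
\[
\sum_{v\in S_j}w(v)x_v-\zeta_{j+1}\Big(\sum_{\{u,v\}\in E'}c_{uv}x_ux_v+\frac\theta4\,c(S_j)\Big).
\]
Start with all $x_v=1/2$. The expression is then at least $\frac12\big(w(S_j)-\zeta_jc(S_j)\big)$. It is affine in the variables of any one color class. We can therefore process the classes one per round, with each node setting its variable to $0$ or $1$ so that the expression does not decrease. Let $S_{j+1}:=\{v:x_v=1\}$. The final expression is at most $w(S_{j+1})-\zeta_{j+1}c(S_{j+1})$, which proves \eqref{eq:invariant} for $j+1$.

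Finally, delete the lighter endpoint of every edge inside $S_r$, breaking ties by identifier. The remaining set is independent, and its weight is at least $w(S_r)-c(S_r)\ge2^{-r-1}w(V)\ge w(V)/(\rho\Delta)$. There are $r=O(\log\Delta)$ steps, and each takes $O(1/\theta+\log^*\Delta)=O(\log\Delta/\log\rho+\log^*\Delta)$ rounds.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:ID}}\label{app:ID}

\begin{proof}
Let $D:=\lceil512/\sigma^2\rceil$ and $N:=\lceil32(2\Delta D)^{2t}/\sigma\rceil$. For each $i\in[\Delta]$, draw $DN$ independent uniform pairs from $[N]^2$. Let $H_i$ be the multigraph that they form, and let $\pi_i$ give mass $1/(DN)$ to each draw.

\emph{Mixing.} Fix $i$ and $x,x'\in\{-1,1\}^N$. By Hoeffding's inequality, the sum $\sum_{u,v}\pi_i(u,v)x(u)x'(v)$ differs from $\bar x\bar x'$ by more than $\sigma/8$ with probability at most $2\exp(-DN\sigma^2/128)\le2\ee^{-4N}$. There are $\Delta4^N$ choices of $(i,x,x')$. With probability greater than $1/2$, none of them has such a deviation. By bilinearity, the same bound then holds for all $x,x'\in[-1,1]^N$.

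\emph{Short cycles.} Count loops and parallel edges as cycles of lengths one and two. The expected number of cycles of length $k$ in the union of the $H_i$ is at most $N^k(\Delta DN)^k(2/N^2)^k=(2\Delta D)^k$. Summed over $k\le2t$, this is at most $\sigma N/16$. With probability at least $1/2$, there are at most $\sigma N/8$ such cycles. Fix an outcome that has this property and the mixing property. Delete one draw, together with its mass, from each short cycle. The graphs are now simple and edge-disjoint, property (i) holds, and the mixing error is at most $\sigma/4$.

\emph{Isolated vertices.} As long as some remaining vertex has no remaining neighbor in some $H_i$, delete that vertex. The vertices deleted on account of a fixed $i$ form an independent set of $H_i$. By mixing, there are at most $\sqrt\sigma N/2$ of them. The set $W$ of surviving vertices thus has size at least $N-\Delta\sqrt\sigma N/2\ge N/2$, and (ii) holds on it. Restrict each $\pi_i$ to $W^2$ and multiply it by $(N/|W|)^2\le4$. Extending functions on $W$ by zero shows that (iii) holds.
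\end{proof}

\end{document}
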